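\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}
\title[Non-removability of packings]{Non-removability of packings and a threshold for the dilatation}
\author{Claude}
\date{Autonomous unpublished manuscript}

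\begin{abstract}
We prove that the residual set of every packing of $\S^n$ by round balls is non-removable for quasiconformal maps. The same holds for packings by flat cells that are uniformly quasiconformal to a ball and meet pairwise in countable sets, which carries the theorem of Ntalampekos on the Sierpi\'nski gasket to all dimensions. For $n\geq 3$ we show that some round packings, among them the Apollonian packing of $\S^3$, are nevertheless removable for $K$-quasiconformal maps when $K$ is close to $1$. Thus, in every dimension $n\geq 3$, removability depends on the dilatation.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about quasiconformal removability in $\S^n$, $n\geq 3$, and its dependence on the dilatation. For $K\geq 1$, call a compact set $X\subset \S^n$ \textit{$K$-removable} if a homeomorphism of $\S^n$ must be quasiconformal as soon as it is $K$-quasiconformal in $\S^n\setminus X$. The set is \textit{quasiconformally removable} if this holds for every $K$. For sets of measure zero, $1$-removability is conformal removability. In the plane the value of $K$ is immaterial, since the dilatation off $X$ can be cancelled by solving a Beltrami equation; see \cite{You15} and \cite{Nta26} for accounts of the planar theory.

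For $n\geq 3$, Liouville's Theorem makes the value $K=1$ exceptional. Ntalampekos and Wu \cite{NW20} point out that the product of a Cantor set with $[0,1]^{n-1}$ is conformally removable but not quasiconformally removable. That set, however, fails to be $K$-removable for every $K>1$. So do Sierpi\'nski spaces, which by the main result of \cite{NW20} are not even $1$-removable. In the other direction, the standard sufficient conditions, such as $\sigma$-finite $(n-1)$-measure \cite[Theorem 35.1]{Vai71} and the quasihyperbolic condition of \cite{JS00}, give removability for all $K$ at once. One may therefore ask whether the planar principle survives once the rigid value $K=1$ is set aside.

\begin{question}\label{Q:dependence}
Let $n\geq 3$. If a compact set $X\subset\S^n$ is $K$-removable for some $K>1$, is it quasiconformally removable?
\end{question}

Few non-removable sets are known in space; see \cite{Bis98} and \cite{NW20}. In the plane, Ntalampekos proved the non-removability of all carpets \cite{Nta21} and of the Sierpi\'nski gasket \cite{Nta19}. The second result is much harder, because the complementary triangles touch and cannot be moved independently. The theorem on carpets was extended to all dimensions in \cite{NW20}, but to our knowledge the theorem on the gasket has had no counterpart for $n\geq 3$.

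We prove such a counterpart, and we use it to answer Question \ref{Q:dependence} in the negative. Let $\B$ be the closed unit ball of $\R^n\subset\R^n\cup\{\infty\}=\S^n$, and let $m$ be the spherical measure.

\begin{definition}\label{def:packing}
A \textit{packing} of $\S^n$, $n\geq 2$, is a sequence of cells $D_i=\psi_i(\B)$, $i\in\N$, where each $\psi_i$ is an orientation-preserving homeomorphism of $\S^n$, such that
\begin{enumerate}[\textup(1)]
\item $D_i\cap D_j$ is at most countable for $i\neq j$,
\item the union of the cells is dense in $\S^n$, and
\item $\diam (D_i)\to 0$.
\end{enumerate}
We write $U_i$ for the interior of $D_i$ and call $X=\S^n\setminus\bigcup_i U_i$ the \textit{residual set}. The packing is \textit{round} if all the maps $\psi_i$ are M\"obius transformations.
\end{definition}

By (1), $U_i\cap D_j=\emptyset$ for $i\neq j$. If the cells are pairwise disjoint, then $X$ is a Sierpi\'nski space. The Sierpi\'nski gasket and the Apollonian gasket are residual sets of packings of $\S^2$ in which cells touch. Our main result requires no regularity of the maps $\psi_i$.

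\begin{theorem}\label{Theorem:main}
For each $n\geq 2$ there is a constant $K^+=K^+(n)$ with the following property. Given a packing of $\S^n$ and positive numbers $a_i$, $i\in\N$, there exists a homeomorphism $f\colon\S^n\to\S^n$ such that, for every $i$, the map $f\circ\psi_i$ is $K^+$-quasiconformal in the interior of $\B$ and $m(f(U_i))\leq a_i$.
\end{theorem}

In particular, the measure of $f(X)$ can be made arbitrarily close to that of $\S^n$.

\begin{corollary}\label{Cor:nonremovability}
If every $\psi_i$ is $L$-quasiconformal in the interior of $\B$, then the residual set is not $K^+L$-removable. In particular, the residual set of a round packing is never $K^+$-removable.
\end{corollary}

For $n=2$ the maps $\psi_i$ can always be chosen conformal in the open disk, so the corollary contains the theorem of \cite{Nta19}, with a different and short proof. For $n\geq 3$ the hypothesis on $\psi_i$ is a true restriction, which is not present in \cite{NW20}. The conclusion also differs from that of \cite{NW20}, where the map is conformal off $X$. This second difference cannot be avoided.

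\begin{theorem}\label{Theorem:removable}
For each $n\geq 3$ there are a constant $K^-=K^-(n)>1$ and a round packing of $\S^n$ whose residual set has measure zero and is $K^-$-removable. For $n=3$ the Apollonian packing is such a packing.
\end{theorem}

The definition of the Apollonian packing is recalled in Section \ref{section:facts}. Since $K$-removability becomes stronger as $K$ increases, the last two statements combine to give the following.

\begin{corollary}\label{Cor:threshold}
For each $n\geq 3$ there are a compact set $X\subset \S^n$ of measure zero and a number $1<\kappa<\infty$ such that $X$ is $K$-removable for $K<\kappa$ and is not $K$-removable for $K>\kappa$. For $n=3$ one may take $X$ to be the residual set of the Apollonian packing.
\end{corollary}

We do not determine $\kappa$. Nor do we know whether some compact set in $\S^n$ has a finite but arbitrarily large threshold.

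The threshold has a simple geometric source. A quasiconformal image of a ball can have a long and thin outward spike, as in the work of Gehring and V\"ais\"al\"a \cite{GV65}. Spikes allow two touching cells to move apart while they keep their point of contact. Drawing one spike stretches the small cells near its foot, and we undo this with further spikes, level by level, in the manner of Bing's shrinking of null sequences \cite{Bin57}. When $n\geq 3$ and $K$ is close to $1$, spikes are ruled out by a form of the stability of Liouville's Theorem \cite{Res94}. The map can then be estimated along chains of touching balls, following Jones and Smirnov \cite{JS00} and the treatment of detour sets in \cite{Nta20}.

Theorem \ref{Theorem:main} and Corollary \ref{Cor:nonremovability} are derived in Section \ref{section:mainproof} from a lemma on a single cell (Lemma \ref{lemma:cell}), which is the subject of Section \ref{section:cell}. Theorem \ref{Theorem:removable} is proved in Section \ref{section:removable}. The results that we quote are stated in Section \ref{section:facts}.

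\section{Proof of main result}\label{section:mainproof}

In this section and the next, all homeomorphisms preserve orientation and $d$ is the chordal distance. A homeomorphism is \textit{supported in} an open set $V$ if it is the identity outside a compact subset of $V$. For an orientation-preserving linear map $A$ between $n$-dimensional inner product spaces, set
\[
K(A)=\max\left\{\frac{\|A\|^n}{\det A},\ \|A^{-1}\|^n\det A\right\}.
\]
Then $K(AB)\leq K(A)K(B)$ and $K(A^{-1})=K(A)$. A diffeomorphism $F$ is $K$-quasiconformal precisely when $K(DF)\leq K$ everywhere. We take $K^+=8K_0$, where $K_0\geq 1$ is the constant of Lemma \ref{lemma:model} below.

\begin{definition}
A homeomorphism $F$ of $\S^n$ is \textit{regular} on a compact set $A\subset \R^n$ if it is a smooth diffeomorphism near $A$ and $K(DF)<K^+$ on $A$.
\end{definition}

The key lemma spreads regularity from a smaller ball to all of $\B$, while keeping the neighbors of $\B$ from being stretched. Distances in its conclusion are Euclidean.

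\begin{lemma}\label{lemma:cell}
Let $0<\lambda<1$, and let $F$ be a homeomorphism of $\S^n$ that is regular on $\lambda\B$. Let $\mathcal D$ be a sequence of compact sets in $\S^n$ whose chordal diameters tend to zero. Suppose that each $D\in\mathcal D$ meets $\B$ in an at most countable subset of $\partial\B$ and is not contained in $\B$. Then for every $\eps>0$ there is a homeomorphism $h$, supported in $\{|x|<1+\eps\}$, such that
\begin{enumerate}[\textup(1)]
\item $F\circ h$ is regular on $\B$ and $m(F(h(\B)))<m(F(\lambda\B))+\eps$,
\item for each $x\in\R^n$, the point $h(x)$ is within $\eps$ of the segment $[\lambda x,x]$, and
\item for each $D\in\mathcal D$, either $h$ moves every point of $D$ by less than $\eps$, or both $D$ and $h(D)$ have diameter less than $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Theorem:main}]
For a homeomorphism $f$ of $\S^n$, consider the metric
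\[
d_f(p,q)=\max\{d(p,q),\,d(f(p),f(q))\}.
\]
Given $N\geq 0$ and $\lambda_1,\dots,\lambda_N\in(0,1)$, we say that $(f,N,(\lambda_i))$ is an \textit{$\eps$-approximation} if
\begin{enumerate}[(a)]
\item for $i\leq N$, the map $f\circ\psi_i$ is regular on $\lambda_i\B$ and $m(f(\psi_i(\lambda_i\B)))<a_i$,
\item for $i\leq N$ and $x\in\B$, the set $\psi_i([\lambda_ix,x])$ has $d_f$-diameter less than $\eps$, and
\item for $i>N$, the cell $D_i$ has $d_f$-diameter less than $\eps$.
\end{enumerate}
The identity, with $N=0$, is a $3$-approximation.

We claim that for every $\eps$-approximation $(f,N,(\lambda_i))$ and every $\eps'\in(0,1)$ there is an $\eps'$-approximation $(f',N',(\lambda_i'))$ with $N'>N$, with $\lambda_i'>1-\eps'$ for all $i\leq N'$, and with
\begin{equation}\label{eq:move}
f'=f\circ H,\qquad d_f(H(p),p)<2\eps\quad\text{for all } p\in \S^n.
\end{equation}

Choose $N'>N$ so that $D_j$ has $d_f$-diameter less than $\eps'/2$ for all $j>N'$. Choose $\eta\in(0,\eps'/2)$ so that $d(f(p),f(q))<\eta$ implies $d_f(p,q)<\eps$. Starting from $f_0=f$, we construct for $i=1,\dots,N'$ a homeomorphism $f_i=f_{i-1}\circ h_i$ and a number $\lambda_i'\in(1-\eps',1)$ such that
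\begin{enumerate}[(i)]
\item $f_i\circ\psi_i$ is regular on $\B$ and $m(f_i(D_i))<a_i$,
\item $h_i$ is supported in an open set $V_i$ on which $d(f_{i-1},f)<\eta$, and which misses $\psi_j(\lambda_j'\B)$ for $j<i$ and $\psi_j(\lambda_j\B)$ for $i<j\leq N$,
\item $d_f(h_i(p),p)<\eps$ for all $p$,
\item $d(f_i,f_{i-1})<\eta/(2N')$ on $D_j$ for $j\leq N'$, $j\neq i$,
\item $\diam f_i(D_j)<\diam f_{i-1}(D_j)+\eta/N'$ for $j>N'$, and
\item the sets $\psi_i([\lambda_i'x,x])$, $x\in\B$, have $d_{f_i}$-diameter less than $\eps'/2$.
\end{enumerate}

Suppose that this has been done for all indices less than $i$. If $i\leq N$, let $\gamma$ be the identity and $F=f_{i-1}\circ\psi_i$. By (a) and (ii), $F$ is regular on $\lambda_i\B$ and $m(F(\lambda_i\B))<a_i$. If $i>N$, use Theorem \ref{Handle:thm} and Lemma \ref{lemma:point} to find a homeomorphism $\gamma$, supported in the interior of $\B$, for which $F=f_{i-1}\circ\psi_i\circ\gamma$ is smooth near the origin and has a conformal derivative there. Then $F$ has the same two properties for some small $\lambda_i>0$.

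In either case, apply Lemma \ref{lemma:cell} to $F$, $\lambda_i$ and the sets $\psi_i^{-1}(D_j)$, $j\neq i$, with a small parameter $\eps_0$ in place of $\eps$. Put $h_i=\psi_i\circ\gamma\circ h\circ\psi_i^{-1}$, so that $f_i\circ\psi_i=F\circ h$. We check that (i)--(v) hold once $\eps_0$ is small enough.

Property (i) follows from (1). By (iv) for the earlier indices, $d(f_{i-1},f)<\eta$ on $D_i$. Hence a small neighborhood $V_i$ of $D_i$ has the properties in (ii), and it contains the support of $h_i$. For $i\leq N$, (iii) follows from (2), (b) and the compactness of $\B$. For $i>N$ it follows from (c), since $h_i$ is supported in an arbitrarily small neighborhood of $D_i$. Finally, $F=f_{i-1}\circ\psi_i$ outside the interior of $\B$, so (iv) and (v) follow from (3) and the uniform continuity of $F$. Here we use that the second alternative in (3) is excluded for the finitely many cells in (iv) when $\eps_0$ is small. Having fixed $h_i$, we obtain (vi) by taking $\lambda_i'$ close to $1$.

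Let $H=h_1\circ\dots\circ h_{N'}$ and $f'=f\circ H=f_{N'}$. Conditions (a), (b), (c) for $(f',N',(\lambda_i'))$ and $\eps'$ follow, respectively, from (i) and (ii), from (iv) and (vi), and from (v). To verify \eqref{eq:move}, we may assume that $p$ lies in some $V_i$, and we take the largest such $i$. Then $q=h_i(p)\in V_i$ and $f(H(p))=f_{i-1}(q)$. By (ii), $d(f(H(p)),f(q))<\eta$, so $d_f(H(p),q)<\eps$. Together with (iii), this proves the claim.

Applying the claim repeatedly, we obtain $2^{-k}$-approximations with maps $f^k$, $k\in\N$. By \eqref{eq:move}, both $f^k$ and their inverses form uniformly Cauchy sequences. Hence $f^k$ converges to a homeomorphism $f$ of $\S^n$. Fix $i\in\N$ and $0<\lambda<\mu<1$. For large $k$, the map $f^k\circ\psi_i$ is regular on $\mu\B$, and
\[
f(\psi_i(\lambda\B))\subset f^k(\psi_i(\mu\B)),\qquad m(f^k(\psi_i(\mu\B)))<a_i.
\]
By Theorem \ref{Convergence:thm}, $f\circ\psi_i$ is $K^+$-quasiconformal in the interior of $\lambda\B$. Letting $\lambda\to 1$ completes the proof.
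\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:nonremovability}]
We argue as in \cite{NW20}. Apply Theorem \ref{Theorem:main} with $a_i=m(U_i)^i$. The resulting map $f$ is $K^+L$-quasiconformal in $\S^n\setminus X$. Suppose that it is quasiconformal on $\S^n$. Then the Jacobian of $f^{-1}$ lies in $L^p$ for some $p>1$ \cite[Theorem 1]{Geh73}. With $\beta=1-1/p$, H\"older's inequality gives
\[
m(U_i)\leq C\,m(f(U_i))^{\beta}\leq C\,m(U_i)^{i\beta}
\]
for all $i$. This is impossible, since the positive numbers $m(U_i)$ tend to zero.
\end{proof}

\section{Proof of Lemma \ref{lemma:cell}}\label{section:cell}

We begin with a straight spike of length $T$ and width about $1$. It matters for us that its dilatation does not depend on $T$, and that it is a vertical map followed by a horizontal one. Write $p=(x,t)\in\R^{n-1}\times\R$ and $\mathbb H=\{t\leq 0\}$.

\begin{lemma}\label{lemma:model}
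There is a constant $K_0=K_0(n)$ such that for each $T\geq 1$ there are diffeomorphisms
\[
S_1(x,t)=(x,u(x,t)),\qquad S_2(x,t)=(\varphi_t(x),t)
\]
of $\R^n$, both equal to the identity outside $\{|x|\leq 2,\ -1\leq t\leq T+1\}$, for which $u(x,t)\geq t$, $u(0,0)=T$, and $K(D(S_2\circ S_1))\leq K_0$ on $\mathbb H$.
\end{lemma}

\begin{proof}
Let $\nu(x,t)=2|(x,t)|-t$, $q=(0,e^{-T}/3)$, and $N(p)=\nu(p-q)$. On $\mathbb H$ the function $N$ is smooth, $\partial_tN\leq -1$, and $N\geq N(0)=e^{-T}$. Fix a smooth non-increasing function $\chi$ that equals $1$ on $(-\infty,1/2]$ and $0$ on $[3/4,\infty)$. On $\mathbb H$ define
\[
u=-\chi(N)\log N+(1-\chi(N))\,t.
\]
Where $N\leq 3/4$ we have $-\log N>t$. It follows that $t\leq u\leq T$ and
\[
\partial_tu=\chi'(N)\,\partial_tN\,(-\log N-t)-\chi(N)\frac{\partial_tN}{N}+1-\chi(N)>0.
\]
Moreover, $u(0,0)=T$, and $u=t$ unless $|p-q|<1/2$. The inequalities $u\geq t$ and $\partial_tu>0$ persist slightly above $\mathbb H$. Since $u\leq T$ on $\mathbb H$, we can extend $u$ smoothly to $\R^n$ so that they hold everywhere and $u=t$ outside the stated cylinder. This defines $S_1$.

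Let $\Phi_s$ be the flow of a fixed smooth vector field on $\R^{n-1}$ that equals $x$ for $|x|\leq 1$ and vanishes for $|x|\geq 2$. Set $\varphi_t=\Phi_{s(t)}$, where $s$ is a smooth function that vanishes outside $[0,T+1]$, satisfies $s(t)=t$ on $[1/2,T]$, and is independent of $T$ on $(-\infty,1]$.

Put $S=S_2\circ S_1$. On $\mathbb H\cap\{N\leq 1/2\}$ we have $u=-\log N\in[\log 2,T]$ and $|x|/N\leq 1/2$. Hence $S(p)=G(p-q)$ there, where
\[
G(x,t)=\left(\frac{x}{\nu(x,t)},\,-\log\nu(x,t)\right).
\]
The map $G$ is a local diffeomorphism on $\mathbb H\setminus\{0\}$, because $\partial_t\nu\neq 0$. It converts dilations into translations, so $K(DG)$ is bounded by its maximum on the unit hemisphere. On $\mathbb H\cap\{N\geq 3/4\}$, $S$ is the identity. On the remaining part of $\mathbb H$ we have $u\leq\log 2<1$. There $DS$ is a continuous function of the pair $(p,e^{-T})$, and it extends to the compact set
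\[
\{(p,e^{-T}): p\in\mathbb H,\ 0\leq e^{-T}\leq 1/e,\ 1/2\leq N\leq 3/4\}
\]
with invertible values. Thus $K(DS)$ is bounded there too, independently of $T$.
\end{proof}

Spikes will be drawn on the sides of earlier spikes. To keep the dilatation from accumulating, we first make the map conformal at the foot of the new spike. This is done by the familiar device of interpolating slowly on a logarithmic scale. For $\delta>0$, fix a smooth function $\chi_\delta\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$, vanishes on $[\delta/2,\infty)$, and satisfies $r|\chi_\delta'(r)|\leq\delta$.

\begin{lemma}\label{lemma:point}
Let $F$ be a homeomorphism of $\S^n$ that is a diffeomorphism near $y\in\R^n$, and let $K>K(DF(y))$. For all small $\delta>0$ there is a diffeomorphism $\xi$, supported in $B(y,\delta)$ and fixing $y$, such that $D(F\circ\xi)(y)$ is conformal and $K(D(F\circ\xi))<K$ in $B(y,\delta)$.
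\end{lemma}

\begin{proof}
Assume that $y=0$. Write $DF(0)=AP$, with $A$ an isometry and $P$ positive definite, and set $\xi(x)=P^{-\chi_\delta(|x|)}x$. Then $D\xi(x)=P^{-\chi_\delta(|x|)}+O(\delta)$. For small $\delta$, the map $\xi$ is therefore a local diffeomorphism, and since it is the identity outside a compact set, it is a diffeomorphism. We have $D(F\circ\xi)(0)=A$. As $\delta\to0$, the derivative of $F\circ\xi$ in $B(0,\delta)$ becomes uniformly close to $AP^{1-\chi_\delta(|x|)}$. The lemma follows, since $K(P^s)=K(P)^s\leq K(P)$ for $0\leq s\leq 1$.
\end{proof}

A homeomorphism $\sigma$ is \textit{radial} if it preserves every ray from the origin, and \textit{outward} if in addition $|\sigma(x)|\geq|x|$ for all $x$.

\begin{lemma}\label{lemma:spike}
Let $F$ be regular on $\B$, let $y\in\partial\B$ and $R>1$, and let $V$ be an open neighborhood of the segment $I=[y,Ry]$. For every $\eps>0$ there are homeomorphisms $\xi$ and $\sigma$, supported in $V$, such that
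\begin{enumerate}[\textup(1)]
\item $\sigma$ is outward and $\sigma(y)=Ry$,
\item $\xi$ moves points by less than $\eps$, and
\item $F\circ\xi\circ\sigma$ is regular on $\B$ and $m(F(\xi(\sigma(\B))))<m(F(\B))+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first precompose $F$ with three homeomorphisms, each supported in $V$ and as close to the identity as we wish. The first is given by Lemma \ref{lemma:point}. After it, $F$ is still regular on $\B$, $DF(y)$ is conformal, and $m(F(\B))$ has grown by less than $\eps/2$. The other two will be the identity near $\B$.

The second makes $F$ a diffeomorphism near $I$. The map is already one near an initial piece of $I$. Divide the rest of $I$ into short edges. Apply Theorem \ref{Handle:thm} with $k=0$ in small disjoint balls about the new vertices, and then with $k=1$ in thin disjoint cylinders about the edges.

The third achieves $K(DF)<2$ on $I$. Use orthonormal coordinates $(t,z)\in\R\times\R^{n-1}$ in which $y=(1,0)$. By the Gram--Schmidt process, for $1\leq t\leq R$ there is a unique upper triangular matrix $Q(t)$, with positive diagonal and first column $y$, such that $DF(ty)Q(t)$ is conformal. It is smooth in $t$, and $Q(1)=\Id$. Alter $Q$ slightly so that it equals $\Id$ near $t=1$ and still $K(DF(ty)Q(t))<2$. Then extend it smoothly, through matrices of the same form, so that $Q=\Id$ outside a compact subset of $(1,R+\delta_0)$, where $\delta_0$ is small. The map
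\[
(t,z)\mapsto (t,z)+\chi_\delta(|z|)\,(Q(t)-\Id)(0,z)
\]
has derivative $\Id+\chi_\delta(|z|)(Q(t)-\Id)+O(\delta)$. The leading term is triangular with positive diagonal, so for small $\delta$ the map is a diffeomorphism. It fixes $I$ pointwise and has derivative $Q(t)$ at $ty$, as required.

Denote the modified map by $F_1=F\circ\xi_1$. Let $\theta$ be a smooth parametrization of a neighborhood of $y$ in $\partial\B$, with $\theta(0)=y$ and $D\theta(0)$ isometric, and put $\Pi(x,t)=e^t\theta(x)$. We choose $\theta$ so that $\Pi$ preserves orientation. The map $\Pi$ sends vertical lines to rays, it sends $\{t\leq 0\}$ into $\B$ and $\{t>0\}$ outside $\B$, and $D\Pi$ is conformal on $\{x=0\}$. For small $w>0$ let
\[
W=\{|x|\leq 2w,\ -w\leq t\leq \log R+w\}.
\]
Then $\Pi(W)\subset V$, $K(D\Pi)<2$ on $W$, $K(DF_1)<2$ on $\Pi(W)$, and $m(F_1(\Pi(W)))<\eps/2$.

Take $S_1,S_2$ from Lemma \ref{lemma:model} with $T=w^{-1}\log R$. Conjugate them by the map $p\mapsto\Pi(wp)$, and extend the results by the identity to diffeomorphisms $\sigma$ and $\xi_2$ of $\S^n$. Then $\sigma$ satisfies (1). The map $\xi_2$ moves points by $O(w)$, so $\xi=\xi_1\circ\xi_2$ satisfies (2). On $\B\setminus\Pi(W)$, the map $F\circ\xi\circ\sigma=F_1\circ\xi_2\circ\sigma$ agrees with $F_1$. On $\B\cap\Pi(W)$ its dilatation is less than $2\cdot2\cdot K_0\cdot 2=K^+$. Finally, it sends $\B$ into $F_1(\B)\cup F_1(\Pi(W))$. This proves (3).
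\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:cell}]
We may assume that $\eps<1$. Since no member of $\mathcal D$ lies in $\B$, there is $\delta\in(0,\eps/10)$ such that every member contained in $(1+\delta)\B$ has diameter less than $\eps/10$.

We construct $h$ together with a radial homeomorphism $g$. Initially $h=g$ is a radial diffeomorphism, supported in $\{|x|<1+\delta\}$, with $g(x)=\lambda x$ near $\B$ and $|g(x)|\geq\lambda|x|$ everywhere. Thus $F\circ h$ is regular on $\B$ and $F(h(\B))=F(\lambda\B)$. We then perform finitely many moves of two kinds, all supported in $\{1-\delta<|x|<1+\delta\}$.
\begin{enumerate}[(A)]
\item Apply Lemma \ref{lemma:spike} to $F\circ h$, and replace $(h,g)$ by $(h\circ\xi\circ\sigma,\,g\circ\sigma)$.
\item Take an outward homeomorphism $\sigma$ supported off $\B$, and replace $(h,g)$ by $(h\circ\sigma,\,g\circ\sigma)$.
\end{enumerate}
Both moves keep $F\circ h$ regular on $\B$. Move (B) changes neither $h\circ g^{-1}$ nor $h(\B)$. Move (A) replaces $h\circ g^{-1}$ by $h\circ\xi\circ g^{-1}$, which can be made as close to it as we wish, and it increases $m(F(h(\B)))$ by as little as we wish. By using summable tolerances, we ensure that (1) holds and that
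\begin{equation}\label{eq:close}
|h-g|<\eps/10
\end{equation}
after any number of moves. Moreover, $|g|$ never decreases, $g(x)=\lambda x$ for $|x|\leq 1-\delta$, and $g$ preserves $(1+\delta)\B$. Hence (2) holds as well.

It remains to choose the moves so as to obtain (3). Let $v=\min\{|g|,1\}$. This is a continuous function on $\S^n$, non-decreasing along rays, and equal to $1$ for $|x|\geq 1+\delta$. Fix an integer $J>10/\eps$ and levels $\ell_j=1-j/J$. For $j=0,1,\dots,J-1$ in turn, we arrange that
\begin{equation}\label{eq:levels}
\text{if } D\in\mathcal D \text{ and } \max_D v\geq\ell_j, \text{ then } \min_D v>\ell_{j+1}.
\end{equation}
At step $j$ we only use moves supported in the open set $\{v<\ell_j\}$. Such moves do not decrease $v$, and they do not change the sets $\{v\geq\ell_i\}$, $i\leq j$. They therefore preserve \eqref{eq:levels} for the earlier indices, and they create no new violation of \eqref{eq:levels} for the index $j$.

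Since $v$ is uniformly continuous, only finitely many members of $\mathcal D$ violate \eqref{eq:levels} at the start of step $j$. Let $Z$ be their union. We have to make $v>\ell_{j+1}$ on $Z$.

Consider first the countable compact set $Z_0=Z\cap\partial\B\cap\{v\leq\ell_{j+1}\}$. Suppose that it is nonempty, and pick a point $y$ in its last nonempty Cantor--Bendixson derivative, which is a finite set. Choose $R>1$ with $\ell_{j+1}<v(Ry)<\ell_j$. The segment $[y,Ry]$ lies in $\{v<\ell_j\}$, so we may perform move (A) along it. The new set $Z_0$ is a compact subset of the old one and does not contain $y$. Thus either its Cantor--Bendixson rank is smaller, or the rank is the same and the last derivative has fewer points. After finitely many moves, $Z_0$ is empty.

Now the compact set $Z_1=Z\cap\{v\leq\ell_{j+1}\}$ is disjoint from $\B$. So is the compact set
\[
Z_2=\{tx: x\in Z_1,\ t\geq 1\}\cap\{v\leq\ell_{j+1}\}.
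\]
Let $b\geq 0$ be a smooth function that is positive on $Z_2$ and has compact support in $\{v<\ell_j\}\setminus\B$. The flow of the vector field $b(x)x$ is outward, and after a sufficiently long time it carries $Z_1$ into $\{v>\ell_{j+1}\}$. Move (B) with this map completes step $j$.

After the last step, let $D\in\mathcal D$. If $\max_Dv=1$, then $v>1-1/J$ on $D$, so $g$ moves the points of $D$ by at most $1/J+\delta$. Otherwise $D\subset(1+\delta)\B$, and so $\diam D<\eps/10$. In this case \eqref{eq:levels} shows that $v=|g|$ oscillates by at most $2/J$ on $D$, and hence $\diam g(D)\leq\diam D+2/J$. In both cases (3) follows from \eqref{eq:close}.
\end{proof}

For a round packing, every map in the construction before the final limit is a diffeomorphism. Theorem \ref{Handle:thm} is then not needed.

\section{Proof of Theorem \ref{Theorem:removable}}\label{section:removable}

Throughout this section $n\geq 3$, distances are Euclidean, and $|\cdot|$ also denotes Lebesgue measure. We first show that maps of small dilatation cannot draw spikes. The statement is false in the plane, even for conformal maps.

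\begin{lemma}\label{lemma:fat}
There are constants $K^->1$ and $C_0$, depending only on $n$, such that every $K^-$-quasiconformal embedding $\phi$ of an open ball $B\subset\R^n$ into $\R^n$ satisfies
\[
\diam\phi(B)\leq C_0|\phi(B)|^{1/n}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the unit ball, let $\Delta(x,r)$ denote closed balls in its hyperbolic metric, and put $s(x)=|\phi(\Delta(x,1))|^{1/n}$. Let $x_\pm$ be the two points of the first coordinate axis at hyperbolic distance $\tau$ from $0$. We fix $\tau$ so large that $\Delta(x_\pm,1)\subset B(\pm e_1,1/2)$ and $|\Delta(x_\pm,1)|\leq 64^{-n}|\Delta(0,1)|$.

Suppose first that $\phi$ is a M\"obius map. Then $\|D\phi(x)\|$ is either constant or equal to $c|x-p|^{-2}$ with $|p|\geq 1$. In the second case, choose the sign so that $|p\mp e_1|\geq|p|$. Then $\|D\phi\|\leq 4c|p|^{-2}$ on $\Delta(x_\pm,1)$, while $\|D\phi\|\geq c|p|^{-2}/4$ on $B$. In both cases, $\min\{s(x_-),s(x_+)\}\leq s(0)/4$.

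It follows that there are $K^->1$ and $C$ such that every $K^-$-quasiconformal $\phi$ satisfies
\begin{equation}\label{eq:stable}
\min\{s(x_-),s(x_+)\}\leq s(0)/2,\qquad \diam\phi(\Delta(0,\tau))\leq Cs(0).
\end{equation}
Otherwise there would be $(1+1/k)$-quasiconformal maps $\phi_k$ violating \eqref{eq:stable} with $C=k$. Normalize them by similarities so that $\phi_k(0)=0$ and $|\phi_k(x_+)|=1$. By Theorem \ref{Convergence:thm}, a subsequence converges locally uniformly to a M\"obius embedding of $B$ into $\R^n$. All the quantities in \eqref{eq:stable} converge to those of the limit, which is a contradiction.

We may assume that $M=|\phi(B)|^{1/n}$ is finite. Take a complete hyperbolic geodesic, points $z_j$, $j\in\Z$, spaced along it at distance $\tau$, and set $s_j=s(z_j)\leq M$. Precomposing $\phi$ with hyperbolic isometries, we obtain from \eqref{eq:stable} that $\min\{s_{j-1},s_{j+1}\}\leq s_j/2$ for all $j$.

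If $s_{j+1}>s_j/2$, then $s_{j-1}\leq s_j/2$, and in particular $s_j>s_{j-1}/2$. So the indices with $s_{j+1}>s_j/2$ form an initial segment of $\Z$. The sequence at least doubles at each step within this segment, and at least halves at each step beyond it. Hence $\sum_js_j\leq 4M$. By the second inequality in \eqref{eq:stable}, the image of the geodesic has diameter at most $4CM$. Since any two points of $B$ lie on a geodesic, the lemma follows.
\end{proof}

We normalize round packings so that $\infty\in U_1$. A \textit{chain} is a finite sequence of balls of the packing in which consecutive members intersect.

\begin{definition}\label{def:chained}
A round packing is \textit{chained} if there is a constant $C_1$ with the following property. For every segment $I\subset\R^n$ parallel to a coordinate axis and every $\eps>0$, there is a chain whose first and last members are within $\eps$ of the two endpoints of $I$, and each of whose members $D$ satisfies
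\[
\dist(D,I)\leq\min\{\eps,\,C_1\diam D\}.
\]
\end{definition}

\begin{prop}\label{prop:chained}
The residual set $X$ of a chained round packing has measure zero and is $K^-$-removable.
\end{prop}

\begin{proof}
Let $f$ be a homeomorphism of $\S^n$ that is $K^-$-quasiconformal off $X$. We may assume that $f(\infty)=\infty$. Let $\rho=\|Df\|$ on $\R^n\setminus X$ and $\rho=0$ on $X$. Since $\|Df\|^n\leq K^-|J_f|$ off $X$, the function $\rho^n$ is locally integrable. Fix a coordinate direction. We show that, for almost every line $\ell$ in this direction,
\begin{equation}\label{eq:ACL}
|f(a)-f(b)|\leq\int_{[a,b]}\rho\,ds\qquad\text{for all } a,b\in\ell.
\end{equation}

For $N\geq 1$, let $G_N(\ell)$ be the sum of $\diam f(D_i)$ over all $i>N$ with $\dist(D_i,\ell)\leq C_1\diam D_i$. Integrating over the lines and using Lemma \ref{lemma:fat} and H\"older's inequality, we get
\begin{align*}
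\int G_N(\ell)\,d\ell&\leq C\sum_{i>N}\diam f(D_i)\,(\diam D_i)^{n-1}\\
&\leq C'\Big(\sum_{i>N}|f(U_i)|\Big)^{1/n}\Big(\sum_{i>N}|U_i|\Big)^{(n-1)/n}.
\end{align*}
The sets $U_i$, $i>1$, are disjoint subsets of a bounded set, and so are their images. Hence the right side tends to zero. As $G_N$ decreases with $N$, it follows that $G_N(\ell)\to 0$ for almost every $\ell$.

Fix such a line on which, in addition, $\rho$ is locally integrable and $f$ is locally absolutely continuous off $X$. Let $a,b\in\ell$ and $N\geq 1$, and put $Y=D_1\cup\dots\cup D_N$. The set $[a,b]\cap Y$ has finitely many components $A$. Each of them meets $X$ in a finite set, so $\diam f(A)\leq\int_A\rho\,ds$. Let $k$ be the number of components of $[a,b]\setminus Y$, and let $\eta>0$. In each of these components choose a compact segment $I$ that reaches to within $\eta$ of both of its ends. Take a chain for $I$ as in Definition \ref{def:chained}, with $\eps<\min\{\eta,\dist(I,Y)\}$. All of its members have index greater than $N$ and contribute to $G_N(\ell)$.

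List the point $a$, the sets $A$ and the members of these chains, and the point $b$, in their order from $a$ to $b$. Consecutive sets in the list intersect, except in at most $2k$ places, where their distance is at most $2\eta$. By deleting loops we may assume that no set is repeated. If $\omega$ is a modulus of continuity of $f$ near $[a,b]$, we obtain
\[
|f(a)-f(b)|\leq\int_{[a,b]}\rho\,ds+G_N(\ell)+2k\,\omega(2\eta).
\]
Letting $\eta\to0$ and then $N\to\infty$ gives \eqref{eq:ACL}.

For the identity map, \eqref{eq:ACL} says that almost every line meets $X$ in a set of zero length. Thus $|X|=0$. For general $f$, it shows that $f$ is absolutely continuous on almost every line parallel to an axis. Since $f$ is $K^-$-quasiconformal in an open set of full measure, the analytic characterization \cite[Theorem 34.6]{Vai71} shows that $f$ is $K^-$-quasiconformal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:removable}]
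By Proposition \ref{prop:chained}, it suffices to construct a chained round packing for each $n\geq 3$ and to show that the Apollonian packing is chained.

\smallskip
\textit{A chained packing of $\S^n$.} Start with $D_1=\{|x|\geq 1\}\cup\{\infty\}$. At stage $k$ we have finitely many balls with disjoint interiors, which we call \textit{old}. Let $\delta(x)$ be the distance from $x$ to their union. Choose $r\in(0,1/k)$ smaller than the radius of every bounded old ball, and so small that any two old balls at distance at most $6r$ intersect. Let $e$ be the coordinate vector whose index is congruent to $k$ modulo $n$. A \textit{column} is a line in the direction $e$ through a point of $3r\Z^n$.

On a column, call a component of $\{\delta<r\}$ \textit{deep} if it contains a point with $\delta<r/2$. A deep component has length at least $2r$. Indeed, if the point is within $r/2$ of $D_1$, then the component contains a ray. If it is within $r/2$ of an old ball of radius $R\geq r$, then the component contains an interval of half-length
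\[
\sqrt{(R+r)^2-(R+r/2)^2}\geq r.
\]

What remains of the column after the deep components are removed is a finite union of compact intervals $[a,b]$. On each of them $\delta\geq r/2$, and $\delta(a)=\delta(b)=r$. Whenever $|a-b|\geq 4r$, we \textit{fill} the interval as follows. We add the two balls of radius $r$ centered at $a$ and $b$, each of which touches an old ball. We join them by a row of equal touching balls, centered on the column, with diameters between $r/2$ and $r$. Doing this on all columns adds finitely many balls, and all interiors remain disjoint. This completes stage $k$.

Every point of a column outside the filled intervals is within $3r$ of an old ball. Two old balls within $3r$ of the same point intersect, by the choice of $r$. So, by connectedness, any segment of the column between consecutive filled intervals can be followed by a chain of old balls, and this chain can be attached to the end balls of the adjacent rows. It follows that every segment $I'$ of a column is followed from end to end by a chain of balls that lie within $3r$ of $I'$ and have diameter at least $r/2$.

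Any segment $I$ in the direction $e$ is within $3\sqrt n\,r$ of a translate $I'$ lying on a column. Each coordinate direction occurs at infinitely many stages, and $r\to0$. Hence the balls of all stages satisfy Definition \ref{def:chained} with $C_1=6+6\sqrt n$. In particular their union is dense, so they form a chained round packing.

\smallskip
\textit{The Apollonian packing.} We use the notation of Theorem \ref{Apollonian:thm}. Outside small horoballs at its ideal vertices, $P$ is compact. Within the horoball at the point $B_j\cap B_k$, it stays at bounded distance from both $\widehat B_j$ and $\widehat B_k$. Hence there is $R>0$ such that every point of $P$ is within hyperbolic distance $R$ of two of the half-spaces $\widehat B_j$. Every other point of $Q$ lies in one of them, and the mirror of $\sigma_i$ misses $\widehat B_i$. Consequently, every point of $Q$ is within $R$ of some $\widehat B_j$, and every point of $Q$ on the mirror of $\sigma_i$ is within $R$ of some $\widehat B_j$ with $j\neq i$.

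Given a segment $I\subset\R^3$ and $t>0$, consider the path $I\times\{t\}$ in the upper half-space model. Perturb it by a hyperbolic distance of at most $1$, so that it passes through finitely many tiles $\gamma Q$, $\gamma\in\Gamma$, and crosses only their faces of codimension one. The tile $\gamma Q$ carries the five mutually tangent balls $\gamma B_j$. It shares the four with $j\neq i$ with the adjacent tile $\gamma\sigma_iQ$.

At each endpoint of the path, select a ball of the tile whose half-space is within $R$ of that point. At each crossing, select such a ball among the four shared ones. Two consecutive selections belong to a common tile, so the selected balls form a chain. For each of them, $\widehat D$ is within distance $R+1$ of a point $(x,t)$ with $x\in I$. This gives $\dist(x,D)\leq 2e^{R+1}t$ and $\diam D\geq e^{-R-1}t$. Since $t$ is arbitrary, the packing is chained.
\end{proof}

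\section{Topological and analytic facts}\label{section:facts}

Three known results were used above. The first is the smoothing of handles of index $0$ and $1$. See \cite{Moi77} and \cite{Mun60} for $n\leq 3$, \cite[Theorem 2.2.2]{Qui82} for $n=4$, and \cite{KS77} for $n\geq 5$.

\begin{theorem}[Handle smoothing]\label{Handle:thm}
Let $n\geq 2$ and $k\in\{0,1\}$. Let $F$ be a topological embedding of $[-1,1]^k\times\R^{n-k}$ into $\S^n$, which for $k=1$ is a smooth embedding near $\{\pm1\}\times\R^{n-1}$. Then there is a homeomorphism $\xi$, supported in $(-1,1)^k\times\R^{n-k}$, such that $F\circ\xi$ is a smooth embedding near $[-1,1]^k\times\{0\}$.
\end{theorem}

The second collects the convergence theorems for quasiconformal maps \cite[Sections 19--21 and 37]{Vai71} and Liouville's Theorem; see also \cite{GMP17}.

\begin{theorem}\label{Convergence:thm}
Let $\phi_k$ be $K_k$-quasiconformal embeddings of a domain $G\subset\R^n$ into $\S^n$, where $K_k\to K<\infty$.
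\begin{enumerate}[\textup(1)]
\item If $\phi_k$ converges locally uniformly to an embedding, then the limit is $K$-quasiconformal.
\item If $\phi_k(G)\subset\R^n$, and $\phi_k(a)=0$ and $|\phi_k(b)|=1$ for two fixed points $a,b\in G$, then a subsequence converges locally uniformly to an embedding of $G$ into $\R^n$.
\item If $n\geq 3$, then a $1$-quasiconformal embedding of $G$ is the restriction of a M\"obius transformation.
\end{enumerate}
\end{theorem}

The third describes the Apollonian packing of $\S^3$, also known as the Soddy or osculatory packing; see \cite{Boy73}, \cite{Max82} and \cite{KN19}. Let $B_1,\dots,B_5$ be closed balls in $\S^3$ with disjoint interiors, mutually tangent at ten distinct points. Let $\sigma_i$ be the reflection in the sphere orthogonal to the four spheres $\partial B_j$, $j\neq i$. This sphere is disjoint from $B_i$, and $\sigma_iB_j=B_j$ for $j\neq i$. Regard $\S^3$ as the boundary of hyperbolic $4$-space, and write $\widehat D$ for the closed half-space determined by a ball $D$.

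\begin{theorem}\label{Apollonian:thm}
The group $\Gamma$ generated by $\sigma_1,\dots,\sigma_5$ is discrete, and the translates of the chamber $Q$ bounded by the five mirrors tile hyperbolic $4$-space. The distinct balls $\gamma B_j$, where $\gamma\in\Gamma$ and $1\leq j\leq 5$, form a round packing of $\S^3$, the \textup{Apollonian packing}. The closure $P$ of $Q\setminus\bigcup_j\widehat B_j$ is a polyhedron of finite volume whose ideal vertices are the ten points $B_j\cap B_k$.
\end{theorem}

\end{document}
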